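\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\NEbar}{\overline{NE}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rto}{\dashrightarrow}
\numberwithin{equation}{section}

\title{Termination of the Sarkisov algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Birational geometry, Sarkisov program, canonical threshold}
\subjclass[2020]{14E30, 14E05, 14E07}

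\begin{document}

\begin{abstract}
  We prove that the Sarkisov algorithm, which untwists a birational map
  of Mori fibre spaces according to its Sarkisov degree, terminates in
  every dimension and for all choices, also for klt pairs and under the
  action of a finite group. For a Cremona transformation, the number of
  links is bounded in terms of the dimension and the degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the Sarkisov algorithm
terminates in every dimension. This statement is also known as the
\emph{strong Sarkisov program}.

Let $f\colon X\rto X'$ be a birational map between Mori fibre spaces
$X\to S$ and $X'\to S'$, and let $\HH$ be the transform on $X$ of a
suitable very ample linear system on $X'$. Define $\mu$ by
$\mu K_X+\HH\equiv_S0$, and let $1/\lambda$ be the canonical threshold
of $\HH$. If $\lambda>\mu$, the algorithm extracts a divisor which
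computes the threshold. If $\lambda\leq\mu$, it picks an extremal ray on
which $\mu K_X+\HH$ is negative. In both cases a two-ray game produces a
Sarkisov link to a new Mori fibre space, and one starts again. By the
Noether--Fano inequalities, the process can stop only when $f$ has become
an isomorphism. The details are recalled in Section~\ref{sec:links}. We
call a maximal sequence of links obtained in this way a \emph{run}.

\begin{thm}\label{thm:main}
  Let $f\colon X\rto X'$ be a birational map between complex projective
  $\Q$-factorial terminal Mori fibre spaces of any dimension, and fix
  $\HH$ as above. Then every run of the Sarkisov algorithm is finite, and
  it factors $f$ into links along which neither $\mu$ nor
  $\max\{\lambda,\mu\}$ increases. There are only finitely many runs.
\end{thm}

We prove this for klt pairs in Theorem~\ref{thm:termination}, and
equivariantly in Theorem~\ref{thm:equivariant}. For Cremona
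transformations the result is uniform.

\begin{thm}\label{thm:cremona}
  For all positive integers $n$ and $d$ there is an integer $N$ with the
  following property. If $f\colon\PP^n\rto\PP^n$ is birational of degree
  at most $d$, and $\HH$ is the transform of the system of hyperplanes,
  then every run for $f$ has at most $N$ links. The Mori fibre spaces
  which occur in all these runs form a bounded family.
\end{thm}

The algorithm was proposed by Sarkisov and Reid, and Corti \cite{Cor95}
established it for threefolds. Bruno and Matsuki \cite{BM97} extended it
to klt threefold pairs. They also explained that in higher dimensions it
would follow from termination of log flips, boundedness of Fano varieties
and the ascending chain condition for log canonical thresholds; see also
\cite[Chapter~13]{Mat02}. Y.~He \cite{He23} reduced the problem to
termination of certain log flips in lower dimensions, and so settled it
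for fourfolds. K\"ahler threefolds are treated in \cite{DM26}. In arbitrary
dimension, Hacon and M\textsuperscript{c}Kernan \cite{HM13} proved that
\emph{some} factorisation into links exists. Their links are not chosen
by means of the Sarkisov degree, and their theorem does not say that the
algorithm stops. The difference between the two statements is discussed
in \cite[\S4]{PS26}.

Besides \cite{BCHM}, we rely on two deep results. The first is a recent
theorem of Hashizume, which follows the work of Han, Qi and Zhuang
\cite{HQZ25}.

\begin{thm}[{\cite[Theorem~1.1]{Has26}}]\label{thm:hashizume}
  If $(X,\Delta)$ is a projective klt pair and $\Delta$ is big, then
  every $(K_X+\Delta)$-Minimal Model Program terminates.
\end{thm}

\begin{thm}[{\cite[Theorems~1.1 and~1.5]{HMX14}}]\label{thm:acc}
  Fix an integer $n$ and a set $I\subseteq[0,1]$ which satisfies the
  descending chain condition. Consider log canonical pairs $(X,\Delta)$
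  of dimension at most $n$ with coefficients in $I$.
  \begin{enumerate}
  \item The log canonical thresholds, with respect to such pairs, of
    $\R$-Cartier divisors with coefficients in $I$ satisfy the ascending
    chain condition.
  \item There is a finite set which contains the coefficients of $\Delta$
    whenever $X$ is projective and $K_X+\Delta\equiv0$.
  \end{enumerate}
\end{thm}

The plan of the proof of Theorem~\ref{thm:main} is that of Corti and of
Bruno and Matsuki. In particular, the idea of passing to the limit of the
canonical thresholds and studying the log canonical centres of the limit
pair is Corti's. To it we add two observations. First, all flips in the
links are flips of klt pairs with big boundary, so
Theorem~\ref{thm:hashizume} can take the place of the termination
conjecture, which remains open. Second, $\max\{\lambda,\mu\}$ is monotone
along the whole run, including the links where $\mu$ drops. This allows
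us to treat all links at once, and to do without the boundedness of Fano
varieties \cite{Bir21}.

We never use the ascending chain condition for canonical thresholds,
which is conjectural in higher dimensions. The part of the argument which
replaces it has the following consequence, independent of
Theorem~\ref{thm:hashizume}.

\begin{thm}\label{thm:resolution}
  Let $X$ be a projective $\Q$-factorial terminal variety, and let
  $X\rto Y$ be a rational map to a projective variety. Then there is a
  sequence $X_r\to\dots\to X_1=X$ of $K$-negative extremal divisorial
  contractions between projective $\Q$-factorial terminal varieties such
  that $X_r\rto Y$ is a morphism.
\end{thm}

The sequence is obtained by repeatedly extracting a divisor which
computes the canonical threshold. Birkar \cite[\S6.13]{Bir26} considers a
process of this kind, and deduces its termination from the conjectural
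ascending chain condition for $\epsilon$-lc thresholds.

\section{Notation and conventions}\label{sec:notation}

We work over $\C$ and follow \cite{KM98}; in particular, $a(E,X,\Delta)$
is the discrepancy of $E$. A \emph{contraction} is a surjective morphism
of normal projective varieties with connected fibres.

Fix a function field $\K$ of dimension $n$. A \emph{model} is a normal
projective variety with function field $\K$, and birational maps between
models induce the identity on $\K$. All canonical divisors are defined by
one rational $n$-form. A \emph{valuation} is the order of vanishing along
a prime divisor on some model. It is \emph{exceptional} over $X$ if its
centre on $X$ is not a divisor.

We fix two further pieces of data. The first is a function $\theta$ from
the set of valuations to a finite subset of $[0,1)\cap\Q$, such that the
sum
\[
\Theta_X=\sum_{E\subset X}\theta(E)E
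\]
is finite on every model $X$. The second is a nonzero finite dimensional
subspace $V\subset\K$. Let $H_X$ be the smallest Weil divisor such that
$\ddiv h+H_X\geq0$ for all nonzero $h\in V$. The divisors $\ddiv h+H_X$
form a linear system $\HH_X$ without fixed components. For $s\geq0$ put
\[
D_X(s)=K_X+\Theta_X+sH_X .
\]
These divisors are compatible with pushforward, and we write $D(s)$ when
the model is understood.

Let $X$ be a $\Q$-factorial model. If $q\colon W\to X$ is a morphism of
models and $E$ is a prime divisor on $W$, let $d_X(E,s)$ be the
coefficient of $E$ in $D_W(s)-q^*D_X(s)$. Thus
\[
d_X(E,s)=a(E,X,\Theta_X)+\theta(E)-s\mult_E\HH_X .
\]
This is a nonincreasing affine function of $s$, and it is identically
zero if $E$ is not exceptional over $X$.

\begin{dfn}
  A $\Q$-factorial model $X$ is
  \begin{enumerate}
  \item \emph{$\theta$-terminal} if $d_X(E,0)>0$ for all $E$ exceptional
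    over $X$;
  \item \emph{$s$-canonical} if $d_X(E,s)\geq0$ for all $E$;
  \item \emph{$s$-klt} if $d_X(E,s)>\theta(E)-1$ for all $E$;
  \item \emph{$s$-lc} if $d_X(E,s)\geq\theta(E)-1$ for all $E$.
  \end{enumerate}
\end{dfn}

Since $\theta<1$, an $s$-canonical model is $s$-klt. We assume throughout
that
\begin{equation}\label{eq:cofinal}
  \text{every model is dominated by a $\theta$-terminal model.}
\end{equation}
This holds for $\theta=0$, which is the only case needed for the theorems
in the introduction. The use of $\theta$ to handle pairs goes back to
\cite{BM97}.

\begin{exa}\label{exa:pairs}
  Let $(Y,B)$ be a projective $\Q$-factorial klt pair with rational
  coefficients. Choose a rational $\varepsilon<1$ such that
  $a(E,Y,B)>-\varepsilon$ for all $E$. Put $\theta(E)=\mult_EB$ if $E$ is a
  divisor on $Y$, and $\theta(E)=\varepsilon$ otherwise. Then $Y$ is
  $\theta$-terminal, and so is every model in a $(K_Y+B)$-Minimal Model
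  Program. If $W\to Y$ is a log resolution and $E$ is exceptional over
  $W$, then $a(E,W,\Theta_W)\geq1-2\varepsilon>-\theta(E)$. Hence
  \eqref{eq:cofinal} holds.
\end{exa}

\begin{lem}\label{lem:boundary}
  Let $X$ be a $\Q$-factorial model, let $H_1,\dots,H_l$ be general
  members of $\HH_X$, and put
  \[
  \Delta_X(s)=\Theta_X+\frac sl(H_1+\dots+H_l)\qquad\text{for }0\leq s<l .
  \]
  Then $X$ is $s$-klt, respectively $s$-lc, if and only if
  $(X,\Delta_X(s))$ is klt, respectively log canonical. If $X$ is
  $s$-lc, then the valuations with $d_X(E,s)=\theta(E)-1$ have finitely
  many centres on $X$.
\end{lem}

\begin{proof}
  Let $q\colon W\to X$ be a log resolution of $(X,\Theta_X)$ such that
  $\HH_W$ is basepoint free, and write $q^*D_X(s)=K_W+\Gamma+sH_W$. Then
  $a(E,W,\Gamma)=d_X(E,s)-\theta(E)$ for every $E$. The crepant pullback
  of $\Delta_X(s)$ is obtained by adding to $\Gamma$ general members of
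  $\HH_W$ with coefficient $s/l<1$, so the first claim follows from
  Bertini's theorem. The centres in the second claim are images of strata
  of $\Supp\Gamma$.
\end{proof}

We have $D_X(s)\sim_\Q K_X+\Delta_X(s)$ for rational $s$. Therefore, on
an $s$-klt model, the Cone and Contraction theorems apply to $D(s)$, its
flips exist, and its Minimal Model Program with scaling over a birational
base terminates \cite[Corollaries~1.4.1 and~1.4.2]{BCHM}.

Let $X\to T$ be a contraction with $\dim T<n$. A \emph{general curve} of
$X\to T$ is a curve cut out on a general fibre by general very ample
divisors. Such curves cover a dense subset of $X$. They meet effective
divisors nonnegatively and big divisors positively, and they can be
chosen to avoid a given closed subset of codimension at least two.

\section{Descending maps and maximal extractions}\label{sec:descending}

All models in this section are $\Q$-factorial. We say that $X$ and $Y$
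\emph{agree at} a valuation $E$ if $X\rto Y$ is an isomorphism at the
generic point of the centre of $E$ on $X$. In that case
$d_X(E,s)=d_Y(E,s)$ for all $s$, and $E$ is exceptional over $X$ if and
only if it is exceptional over $Y$.

\begin{dfn}
  The map $X\rto Y$ is \emph{$s$-descending} if $d_Y(E,s)>d_X(E,s)$ for
  every valuation $E$ at which $X$ and $Y$ do not agree.
\end{dfn}

A composite of $s$-descending maps is $s$-descending. By
\cite[Lemma~3.38]{KM98}, $D(s)$-flips and $D(s)$-divisorial contractions
are $s$-descending.

\begin{lem}\label{lem:terminal}
  Let $X\rto Y$ be $s$-descending. If $X$ is $\theta$-terminal and
  $s$-canonical, then so is $Y$.
\end{lem}

\begin{proof}
  Clearly $Y$ is $s$-canonical. Let $E$ be exceptional over $Y$. If $X$
  and $Y$ agree at $E$, then $d_Y(E,0)=d_X(E,0)>0$. Otherwise
  $d_Y(E,0)\geq d_Y(E,s)>d_X(E,s)\geq0$.
\end{proof}

\begin{dfn}
  The \emph{canonical threshold} of a $\theta$-terminal model $X$ is
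  \[
  c(X)=\sup\{s\geq0\mid X\text{ is $s$-canonical}\}.
  \]
  If it is finite, a valuation $E$ is \emph{crepant} if it is exceptional
  over $X$ and $d_X(E,c(X))=0$. A \emph{maximal extraction} is a morphism
  of $\theta$-terminal models $Z\to X$ whose exceptional locus is a
  single crepant divisor.
\end{dfn}

If $p\colon Z\to X$ is a maximal extraction of $E$, then $-E$ is
$p$-ample by \cite[Lemma~2.62]{KM98}. Hence
$Z=\Proj_X\bigoplus_{j\geq0}p_*\OO_Z(-jE)$ is determined by $E$. The
construction in the next lemma is Corti's \cite{Cor95}.

\begin{lem}\label{lem:extraction}
  Let $X$ be $\theta$-terminal, and put $c=c(X)$. If $\HH_X$ is basepoint
  free, then $c=\infty$. Otherwise:
  \begin{enumerate}
  \item $c$ is a positive rational number, and there are finitely many
    crepant valuations;
  \item a maximal extraction exists;
  \item if $p\colon Z\to X$ is a maximal extraction of $E$, then
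    $b=\mult_E\HH_X$ is positive, and
    \begin{equation}\label{eq:extraction}
      D_Z(s)=p^*D_X(s)-(s-c)bE .
    \end{equation}
    Moreover, $d_Z(F,c)=d_X(F,c)$ for every $F$, and $X\rto Z$ is
    $s$-descending for every $s>c$.
  \end{enumerate}
\end{lem}

\begin{proof}
  By \eqref{eq:cofinal} there is a $\theta$-terminal model
  $q\colon W\to X$ such that $\HH_W$ is basepoint free. Put
  $R(s)=D_W(s)-q^*D_X(s)$. For every valuation $F$ we have
  \[
  d_X(F,s)=d_W(F,0)+\mult_FR(s),
  \]
  so $X$ is $s$-canonical if and only if $R(s)\geq0$. Every
  $q$-exceptional divisor has positive coefficient in $R(0)$, and $R(s)$
  is independent of $s$ precisely when $\HH_X$ is basepoint free. If it
  is not, then $c$ is positive and rational, and the crepant valuations
  are the $q$-exceptional divisors outside $\Supp R(c)$. There is at
  least one of these. This proves (1).

  Run a $D(c)$-Minimal Model Program with scaling on $W$ over $X$. By the
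  Negativity Lemma it contracts exactly the components of $R(c)$. Thus it
  ends with a model $W'\neq X$ all of whose exceptional divisors over $X$
  are crepant. Next, run a $D(0)$-Minimal Model Program with scaling on
  $W'$ over $X$. This contracts all exceptional divisors, so it ends with
  $X$, as $X$ is $\Q$-factorial. Its last step is a morphism, hence a
  divisorial contraction. All models in the two programs are
  $\theta$-terminal by Lemma~\ref{lem:terminal}, and (2) follows.

  Finally, $d_X(E,0)>0=d_X(E,c)$ gives $b>0$ and \eqref{eq:extraction}.
  Therefore
  \[
  d_Z(F,s)=d_X(F,s)+(s-c)b\mult_FE .
  \]
  If $\mult_FE=0$, then the centre of $F$ on $Z$ is not contained in $E$,
  so $X$ and $Z$ agree at $F$. This proves (3).
\end{proof}

\begin{lem}\label{lem:lc}
  Let $s>0$ be a real number, and let $X_k$ be a sequence of
  $\theta$-terminal models with $\liminf c(X_k)\geq s$. Then $X_k$ is
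  $s$-lc for $k\gg0$.
\end{lem}

\begin{proof}
  Fix an integer $l>s$. In the notation of Lemma~\ref{lem:boundary}, let
  $\tau_k$ be the log canonical threshold of $\frac1l\sum H_i$ with
  respect to $(X_k,\Theta_{X_k})$. Then $\tau_k\geq\min\{c(X_k),l\}$. If
  $\tau_k<s$ for infinitely many $k$, these numbers converge to $s$ from
  below, which contradicts Theorem~\ref{thm:acc}(1).
\end{proof}

The following is our substitute for the ascending chain condition for
canonical thresholds.

\begin{thm}\label{thm:finite}
  Let $s>0$ be a real number, and let $X_1\rto X_2\rto\cdots$ be a
  sequence of $\theta$-terminal models with $\liminf c(X_k)\geq s$.
  Assume that for each $k$ one of the following holds:
  \begin{enumerate}
  \item $X_k\rto X_{k+1}$ is $s$-descending;
  \item $X_{k+1}\to X_k$ is a maximal extraction, and $c(X_k)\leq s$.
  \end{enumerate}
  Then \textup{(2)} holds for only finitely many $k$.
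\end{thm}

\begin{proof}
  Write $d_k=d_{X_k}$. By Lemma~\ref{lem:extraction}(3), the sequence
  $d_k(E,s)$ is nondecreasing for every $E$.

  We first show that some $X_k$ is $s$-klt. This is clear if
  $c(X_k)\geq s$ for some $k$, so assume that $c(X_k)<s$ for all $k$. Then
  $c(X_k)$ converges to $s$, and all maps in the sequence are
  $s$-descending by Lemma~\ref{lem:extraction}(3). By Lemma~\ref{lem:lc}
  we may assume that $X_1$ is $s$-lc. Consider the decreasing sets
  \[
  P_k=\{E\mid d_k(E,s)=\theta(E)-1\}.
  \]
  Since $X_1\rto X_k$ is $s$-descending, a valuation $E\in P_1$ belongs to
  $P_k$ if and only if $X_1$ and $X_k$ agree at $E$. This depends only on
  the centre of $E$ on $X_1$, and there are finitely many such centres by
  Lemma~\ref{lem:boundary}. Hence the sets $P_k$ stabilise. Suppose that
  some $E$ lies in all of them. Then
  \[
  d_1\big(E,c(X_k)\big)=d_k\big(E,c(X_k)\big)\geq0
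  \]
  for all $k$, and in the limit $d_1(E,s)\geq0>\theta(E)-1$, a
  contradiction. So $P_k$ is empty for $k\gg0$. After discarding finitely
  many terms, we may thus assume that all $X_k$ are $s$-klt.

  Let $\Sigma_k$ be the set of valuations $E$ which are exceptional over
  $X_k$ and satisfy $d_k(E,s)\leq0$. These have nonpositive discrepancy
  with respect to the klt pair $(X_k,\Delta_{X_k}(s))$, so $\Sigma_k$ is
  finite by \cite[Proposition~2.36]{KM98}. It is enough to show that
  $\Sigma_{k+1}\subseteq\Sigma_k$, with strict inclusion in case (2).

  Let $E\in\Sigma_{k+1}$. Then $d_k(E,s)\leq0$, and we must check that $E$
  is exceptional over $X_k$. This is clear in case (2). In case (1),
  either $X_k$ and $X_{k+1}$ agree at $E$, or $d_k(E,s)<0$; both imply
  that $E$ is exceptional over $X_k$. Finally, in case (2) the extracted
  divisor lies in $\Sigma_k\setminus\Sigma_{k+1}$, because
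  $c(X_k)\leq s$.
\end{proof}

\begin{cor}\label{cor:resolution}
  There is no infinite sequence $\cdots\to X_2\to X_1$ of maximal
  extractions.
\end{cor}

\begin{proof}
  Suppose there is one. The thresholds $c_k=c(X_k)$ are finite, and they
  are nondecreasing by Lemma~\ref{lem:extraction}(3). Let $x$ be a base
  point of $\HH_{X_k}$. The coefficients of the components of
  $\Delta_{X_k}(c_k)$ through $x$ add up to at least $c_k$. For a
  $\Q$-factorial log canonical pair such a sum is at most $n$
  \cite[Theorem~18.22]{K92}. Hence $s=\lim c_k$ is finite, and this
  contradicts Theorem~\ref{thm:finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
  Take $\theta=0$, and let $V$ define the composite of $X\rto Y$ with a
  projective embedding of $Y$. By Lemma~\ref{lem:extraction} we can
  perform maximal extractions as long as the linear system has base
  points, and this stops by Corollary~\ref{cor:resolution}. For each
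  extraction $p\colon Z\to X_k$ we have $K_Z=p^*K_{X_k}+aE$ with $a>0$, so
  $-K_Z$ is $p$-ample.
\end{proof}

\section{Sarkisov links}\label{sec:links}

In this section we recall the algorithm from \cite{Cor95,BM97}. We give
proofs, because we need to know for which $s$ the links are
$s$-descending.

A \emph{Mori fibre space} is a contraction $\varphi\colon X\to S$ such
that $X$ is a $\theta$-terminal model, $\dim S<n$, $\rho(X/S)=1$, and
$-(K_X+\Theta_X)$ is $\varphi$-ample. Fix a Mori fibre space
$\varphi'\colon X'\to S'$. From now on, $V$ is chosen so that $\HH_{X'}$
is very ample and
\[
D_{X'}(t')\sim_\Q\varphi'^*A'
\]
for a rational $t'>0$ and an ample $\Q$-divisor $A'$ on $S'$. Then $H_X$
is big on every model $X$, and so is $\Delta_X(s)$ for $s>0$.

Let $\varphi\colon X\to S$ be another Mori fibre space, with extremal ray
$R$. As $H_X\cdot R>0$, there is a unique positive rational number
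$t=t(X/S)$ such that $D_X(t)\cdot R=0$. By the Contraction theorem,
\[
D_X(t)\sim_\Q\varphi^*L
\]
for a $\Q$-Cartier $\Q$-divisor $L$ on $S$. Put $c=c(X)$. The numbers in
the introduction are $\mu=1/t$ and $\lambda=1/c$.

\begin{lem}[Noether--Fano inequalities]\label{lem:NF}
  We have $t\leq t'$. If $c\geq t$ and $D_X(t)$ is nef, then $X\rto X'$ is
  an isomorphism of Mori fibre spaces.
\end{lem}

\begin{proof}
  Let $p\colon W\to X$ and $q\colon W\to X'$ be a common resolution. Then
  $D_W(t')=q^*D_{X'}(t')+F'$, where $F'\geq0$ and the components of $F'$
  are all the $q$-exceptional divisors. Hence $D_X(t')$ is
  pseudoeffective, and intersecting with a general curve of $\varphi$
  gives $t\leq t'$.

  Assume that $c\geq t$ and that $D_X(t)$ is nef. Then
  $D_W(t)=p^*D_X(t)+F$ with $F\geq0$ exceptional over $X$, and the same
  argument gives $t'\leq t$. So $t=t'$, and $F=F'$ by the Negativity
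  Lemma. Thus every $q$-exceptional divisor is $p$-exceptional. It follows
  that $\rho(X)\leq\rho(X')$, with equality only if $X\rto X'$ is an
  isomorphism in codimension one. Further,
  $p^*\varphi^*L\sim_\Q q^*\varphi'^*A'$, so by the Rigidity Lemma
  $W\to S'$ factors through a contraction $S\to S'$. Therefore
  \[
  \rho(X)=\rho(S)+1\geq\rho(S')+1=\rho(X'),
  \]
  and equality holds. We conclude that $S\simeq S'$, and that $X$ and $X'$
  are isomorphic in codimension one. As $H_X$ and $H_{X'}$ are both ample
  over $S$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:face}
  Assume that $c\geq t$ and that $D_X(t)$ is not nef. Then there is a
  $D_X(t)$-negative extremal ray $Q$ such that $Q+R$ is a face of
  $\NEbar(X)$. There are finitely many such rays, and for each of them
  the face $Q+R$ can be contracted.
\end{lem}

\begin{proof}
  Let $A$ be an ample divisor on $S$, and let $r>0$ be the smallest number
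  such that $N=D_X(t)+r\varphi^*A$ is nef. The face
  $F=N^\perp\cap\NEbar(X)$ contains $R$. By the Cone theorem,
  $\NEbar(X)=R+\mathcal C$ for a closed subcone $\mathcal C$ which does not
  contain $R$. If $F=R$, then $N$ is positive on
  $\mathcal C\setminus\{0\}$, so $N-\varepsilon\varphi^*A$ is nef for small
  $\varepsilon>0$, against the choice of $r$. Thus $F\neq R$.

  The divisor $D_X(t)$ is negative on $F\setminus R$, and $H_X$ is positive
  on $R\setminus\{0\}$. By compactness, $D_X(t-\delta)$ is negative on
  $F\setminus\{0\}$ for small rational $\delta>0$, so $F$ is polyhedral by
  the Cone theorem. Any two-dimensional face of $F$ containing $R$ has the
  required form $Q+R$.

  Every face $Q+R$ as in the statement is $D_X(t-\delta)$-negative for
  small $\delta>0$, hence it can be contracted. Since $\Delta_X(t)$ is big,
  there are finitely many $D_X(t)$-negative extremal rays
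  \cite[Corollary~3.8.2]{BCHM}.
\end{proof}

\paragraph{\textbf{The Sarkisov algorithm}}
If $c\geq t$ and $D_X(t)$ is nef, the algorithm stops. Otherwise, put
$m=\min\{c,t\}$, and choose a contraction $Z\to T$ with $\rho(Z/T)=2$ as
follows.
\begin{itemize}
\item[(A)] If $c<t$, choose any maximal extraction $Z\to X$, and put
  $T=S$.
\item[(B)] If $c\geq t$, choose any ray $Q$ as in Lemma~\ref{lem:face}.
  Put $Z=X$, and let $Z\to T$ be the contraction of $Q+R$.
\end{itemize}
In both cases $Z$ is $\theta$-terminal and $m$-canonical, and $D(m)$ is
zero on one extremal ray $P_0$ of $\NEbar(Z/T)$ and negative on the other
ray $Q_0$. Now run the $D(m)$-Minimal Model Program over $T$. It begins
with $r\geq0$ flips
\[
Z=Z_0\rto Z_1\rto\cdots\rto Z_r ,
\]
finite in number by Theorem~\ref{thm:hashizume}. For $j\geq1$, denote by
$P_j$ the flipped ray of $\NEbar(Z_j/T)$ and by $Q_j$ the other ray. Since
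$D(m)\cdot P_j>0$, this \emph{two-ray game} involves no choices. It ends
in one of three ways.
\begin{itemize}
\item[(a)] $Q_r$ is negative and of fibre type. Put $X^+=Z_r$, and let
  $X^+\to S^+$ be the contraction of $Q_r$.
\item[(b)] $Q_r$ is negative and divisorial. Let $Z_r\to X^+$ be its
  contraction, and put $S^+=T$.
\item[(c)] $D(m)\cdot Q_r\geq0$. We show below that $Q_r$ is then
  $(K_{Z_r}+\Theta_{Z_r})$-negative and of fibre type, and we define
  $X^+\to S^+$ as in (a).
\end{itemize}
The map $X\rto X^+$ is a Sarkisov link, of type I or II in case (A) and
of type III or IV in case (B). The algorithm continues with $X^+\to S^+$.

\begin{lem}\label{lem:link}
  The contraction $X^+\to S^+$ is well defined and is a Mori fibre space.
  We have $t(X^+/S^+)\geq t$ and $c(X^+)\geq m$. Moreover:
  \begin{enumerate}
  \item in case \textup{(A)}, the map $Z\rto X^+$ is $s$-descending for
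    every $s\in[c,t]$;
  \item in case \textup{(B)}, the map $X\rto X^+$ is a composite of
    $D(t)$-flips and $D(t)$-divisorial contractions, and there is at
    least one of these if $t(X^+/S^+)=t$.
  \end{enumerate}
\end{lem}

\begin{proof}
  By Lemma~\ref{lem:terminal}, $X^+$ is $\theta$-terminal and
  $m$-canonical. Once the contraction $X^+\to S^+$ is defined, let $R^+$ be
  its ray. We will show that
  \begin{equation}\label{eq:nonpositive}
    D(t)\cdot R^+\leq0 .
  \end{equation}
  As $H_{X^+}\cdot R^+>0$, this implies that $X^+\to S^+$ is a Mori fibre
  space and that $t(X^+/S^+)\geq t$.

  Consider case (A), and write $E$ for the extracted divisor and for its
  pushforwards. By \eqref{eq:extraction}, on every model in the game we
  have
  \begin{equation}\label{eq:E}
    D(t)\sim_{\Q,S}-(t-c)bE .
  \end{equation}
  So $D(t)$ is nonpositive, and $D(c)$ is negative, on a general curve of
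  $Z_r\to S$. Hence (c) does not occur. Intersecting \eqref{eq:E} with a
  general curve of $X^+\to S^+$ gives \eqref{eq:nonpositive}.

  We claim that $E\cdot Q_j>0$ whenever the contraction of $Q_j$ is
  birational. We have $E\cdot P_0<0$. Assume that $E\cdot P_j<0$, and let
  $C$ be a general curve of $Z_j\to S$. Its class lies in $P_j+Q_j$ but
  not in $Q_j$, and $E\cdot C\geq0$. This forces $E\cdot Q_j>0$. If $Q_j$
  is flipped, then $E\cdot P_{j+1}<0$, and the claim follows by induction.
  By \eqref{eq:E}, each birational step of the game is negative for
  $D(t)$ as well as for $D(c)$. Thus it is negative for $D(s)$ whenever
  $c\leq s\leq t$, which proves (1).

  Consider case (B), where $m=t$. A general curve of $X\to S$ lies in the
  locus where $X\rto Z_r$ is an isomorphism, so its image $C\subset Z_r$
  satisfies $D(t)\cdot C=0$. In ending (a), the inequality
  \eqref{eq:nonpositive} holds and is strict. In ending (b), let
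  $g\colon Z_r\to X^+$ be the contraction. Then
  $D_{Z_r}(t)\geq g^*D_{X^+}(t)$, hence $D(t)\cdot g_*C\leq0$, which is
  \eqref{eq:nonpositive}. In ending (c) we have $r\geq1$, so
  $D(t)\cdot P_r>0$ and $C$ spans $Q_r$. Thus $Q_r$ is trivial for $D(t)$,
  negative for $D(0)$, and of fibre type.

  Finally, if there is no birational step, then the game ends with (a),
  and $t(X^+/S^+)>t$. This proves (2).
\end{proof}

\section{Termination}\label{sec:termination}

Theorem~\ref{thm:main} is the case $\theta=0$ of the following result. By
Example~\ref{exa:pairs}, it also applies to any two log Mori fibre spaces
obtained by the Minimal Model Program from one projective $\Q$-factorial
klt pair with rational coefficients.

\begin{thm}\label{thm:termination}
  Let $X\to S$, $X'\to S'$ and $V$ be as in Section~\ref{sec:links}. Then
  every run of the Sarkisov algorithm starting from $X\to S$ is finite and
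  ends with $X'\to S'$. The numbers $t$ and $\min\{c,t\}$ are nondecreasing
  along each run, and there are finitely many runs.
\end{thm}

\begin{proof}
  Let $X_k\to S_k$ be the Mori fibre spaces in a run, and put
  \[
  c_k=c(X_k),\qquad t_k=t(X_k/S_k),\qquad m_k=\min\{c_k,t_k\}.
  \]
  By Lemmas~\ref{lem:link} and~\ref{lem:NF}, the sequences $t_k$ and $m_k$
  are nondecreasing and bounded by $t'$. Assume that the run is infinite,
  and let $s=\lim m_k$. Then $s>0$ and $\liminf c_k\geq s$.

  We claim that $t_k\geq s$ for $k\gg0$. If not, then $m_k\leq t_k<s$ for
  all $k$, so the sequence $t_k$ converges to $s$ and takes infinitely
  many values. By Lemma~\ref{lem:lc}, the model $X_k$ is $s$-lc, and hence
  $t_k$-lc, for $k\gg0$. Apply Lemma~\ref{lem:boundary} with a fixed
  integer $l>s$, and let $\Gamma_k$ be the restriction of
  $\Delta_{X_k}(t_k)$ to a general fibre $F_k$ of $X_k\to S_k$. Then
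  $(F_k,\Gamma_k)$ is log canonical and $K_{F_k}+\Gamma_k\equiv0$. Each
  coefficient of $\Gamma_k$ is a value of $\theta$ or equals $t_k/l$, and
  $t_k/l$ does occur because $H_{X_k}$ is ample on $F_k$. As $t_k$ is
  nondecreasing, all these coefficients lie in a set which satisfies the
  descending chain condition. This contradicts Theorem~\ref{thm:acc}(2),
  and the claim is proved.

  After discarding finitely many links, we therefore have
  \[
  m_k\leq s\leq t_k\qquad\text{for all }k .
  \]
  If the $k$-th link is as in case (A), with maximal extraction
  $Y_k\to X_k$, then $c_k\leq s\leq t_k$. Hence $Y_k\rto X_{k+1}$ is
  $s$-descending by Lemma~\ref{lem:link}(1), and $c(Y_k)\geq c_k$ by
  Lemma~\ref{lem:extraction}(3). If the link is as in case (B), then
  $m_k=t_k=s$, and $X_k\rto X_{k+1}$ is $s$-descending by
  Lemma~\ref{lem:link}(2). Thus Theorem~\ref{thm:finite} applies to the
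  sequence formed by all the $X_k$ and $Y_k$, and it shows that case (A)
  occurs finitely many times.

  So there is an index $k_0$ after which all links are as in case (B), with
  $t_k=s$. In particular, $s$ is rational and $X_{k_0}$ is $s$-canonical.
  By Lemma~\ref{lem:link}(2), each of these links contains at least one
  $D(s)$-flip or $D(s)$-divisorial contraction. Together they form an
  infinite Minimal Model Program for the klt pair
  $(X_{k_0},\Delta_{X_{k_0}}(s))$. Its boundary is big, which contradicts
  Theorem~\ref{thm:hashizume}.

  Hence every run is finite, and it ends with $X'\to S'$ by
  Lemma~\ref{lem:NF}. By Lemmas~\ref{lem:extraction}(1) and~\ref{lem:face}
  there are finitely many choices for each link, so there are finitely
  many runs by K\"onig's lemma.
\end{proof}

\section{Cremona transformations of bounded degree}

Here $\theta=0$, both Mori fibre spaces are projective spaces over a
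point, and $t'=n+1$. We show that on a general member of a family of maps
the algorithm has no choices other than those which it has on the
geometric generic member.

\begin{proof}[Proof of Theorem~\ref{thm:cremona}]
  Every birational map of degree at most $d$ is given by $n+1$ forms of
  degree $d$, possibly with a common factor, and hence by a point of a
  fixed projective space. By Noetherian induction, it is enough to consider
  an irreducible closed subset $B$ of this space in which such points are
  dense, and to prove the theorem over a nonempty open subset of $B$.

  Let $\Omega$ be an algebraic closure of $\C(B)$, and let $f$ be the
  corresponding self-map of $\PP^n_\Omega$. It is birational, since
  dominance and the degree of the extension of function fields are
  constant over an open subset of $B$. The field $\Omega$ is isomorphic to
  $\C$, so by Theorem~\ref{thm:termination} there are finitely many runs
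  for $f$, all finite. We form the finite list consisting of:
  \begin{itemize}
  \item all varieties and contractions in these runs, including those in
    the two-ray games;
  \item for every Mori fibre space $X\to S$ in these runs and every
    crepant valuation $E$ of $X$, the $\Q$-factorial model $Z_E\to X$ whose
    only exceptional divisor is $E$, which exists by
    \cite[Corollary~1.4.3]{BCHM};
  \item a common resolution $W$ of all these models.
  \end{itemize}
  For each such $X\to S$ with $c\geq t$, we also write
  $D_X(t)\sim_\Q K_X+\Gamma+A$, where $(X,\Gamma)$ is klt and $A$ is ample.

  Spread out all these data over a smooth variety $U$ which is dominant
  and generically finite over $B$. We indicate the fibre over a closed
  point $u\in U$ by a subscript. After shrinking $U$, we may assume that
  the following hold for all $u$.

  (i) The fibres of the listed varieties are normal, and $W_u$ is smooth.
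  Contractions specialise to contractions, with corresponding exceptional
  loci and exceptional prime divisors. The finitely many ampleness
  conditions, $\Q$-linear equivalences and pullback formulas which occur
  are preserved, the free system $\HH_W$ specialises to $\HH_{W_u}$, and
  the pairs $(X_u,\Gamma_u)$ are klt. In particular, $X$ and $X_u$ have the
  same $c$ and $t$, and their crepant valuations correspond to each other.

  (ii) For every listed variety $Y$, specialisation identifies
  $N^1(Y)_\R$ with $N^1(Y_u)_\R$, compatibly with the listed morphisms.
  Indeed, $Y$ is a klt rational variety, or the image of one under the
  contraction of a negative face for a klt pair. Hence $H^i(Y,\OO_Y)=0$ for
  $i>0$ by Kawamata--Viehweg vanishing, and the same holds for general
  $Y_u$. By the exponential sequence, the Picard numbers of $Y$ and $Y_u$
  equal their second Betti numbers, and these agree for general $u$ by
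  constructibility and proper base change in \'etale cohomology. Finally,
  a basis of $N^1(Y)_\R$ stays independent on $Y_u$, as one sees by
  spreading out curves which span $N_1(Y)_\R$.

  (iii) For each $X\to S$ with $c\geq t$, every irreducible component of
  the $U$-scheme of morphisms from $\PP^1$ to the fibres $X_u$, of
  $A$-degree at most $2n$, dominates $U$. This can be arranged because
  that scheme is of finite type.

  Assume that $X\to S$ occurs in a run for $f$ and that $X_u\to S_u$ occurs
  in a run for $f_u$. We claim that every link which the algorithm can
  perform on $X_u$ is the fibre of a link which it can perform on $X$.

  In case (A), the link starts with a maximal extraction of $E_u$, for
  some crepant valuation $E$ of $X$. This extraction is $(Z_E)_u$, since
  on the latter $E_u$ is the only exceptional divisor and $-E_u$ is
  relatively ample. Comparing discrepancies on $W$ and $W_u$, we see that
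  $Z_E$ is terminal. Hence $Z_E\to X$ is a maximal extraction.

  In case (B), the link starts with a face $Q+R$ of $\NEbar(X_u)$. By
  \cite[Theorem~3.7]{KM98}, the ray $Q$ is spanned by a rational curve $C$
  with $-(K_{X_u}+\Gamma_u)\cdot C\leq2n$, and then $A_u\cdot C<2n$.
  Identify $N_1(X)_\R$ with $N_1(X_u)_\R$ by (ii). By (iii), the class of
  $C$ lies in $\NEbar(X)$, and so does $R$. On the other hand,
  $\NEbar(X)\subseteq\NEbar(X_u)$ by openness of ampleness. Therefore
  $Q+R$ is a face of $\NEbar(X)$, and $Q$ is an allowed choice on $X$. If
  $X\to T$ is the contraction of this face, then $X_u\to T_u$ contracts
  $Q+R$ and has relative Picard number two by (ii). So it is the
  contraction of $Q+R$ on $X_u$.

  In both cases, the link on $X_u$ starts from the fibre $Z_u\to T_u$ of an
  allowed contraction $Z\to T$. By (i) and (ii), the steps of the two-ray
  game of $Z\to T$ specialise to extremal contractions and flips of the
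  same kind, on which $D(m)$ has the same sign. As the game involves no
  choices, they form the two-ray game of $Z_u\to T_u$. This proves the
  claim.

  By induction, every run for $f_u$ is the fibre of a run for $f$. The
  image of $U$ contains a nonempty open subset of $B$, and the theorem
  follows.
\end{proof}

\section{Equivariant case}

Let a finite group $G$ act on $\K$ by $\C$-automorphisms, preserving
$\theta$ and $V$. We now allow only models and contractions on which $G$
acts biregularly. We read $\Q$-factorial as $G\Q$-factorial, we let a
maximal extraction extract one $G$-orbit of crepant divisors, and we
replace $N^1$, $N_1$ and $\NEbar$ by their invariant parts. We assume
\eqref{eq:cofinal} in this category. By equivariant resolution, it holds
for $\theta=0$, and in Example~\ref{exa:pairs} for an invariant pair.

\begin{thm}\label{thm:equivariant}
  Theorem~\ref{thm:termination} holds for $G$-Mori fibre spaces and the
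  $G$-equivariant Sarkisov algorithm.
\end{thm}

\begin{proof}
  On a $G\Q$-factorial model, $K_X+\Theta_X$ and $H_X$ are $\Q$-Cartier.
  Hence the functions $d_X(E,s)$ are defined and constant on orbits, and
  Lemma~\ref{lem:boundary} holds with the same proof. We apply
  Theorem~\ref{thm:acc} to the same boundaries $\Delta_X(s)$ as before. If
  $X$ is $s$-klt, the average of the translates of $\Delta_X(s)$ is an
  invariant klt boundary in the same class, so the equivariant Minimal
  Model Program \cite{Pro21} is available for $D(s)$. Replace each general
  curve by the sum of its translates. Then the proofs of the lemmas in
  Sections~\ref{sec:descending} and~\ref{sec:links}, and of
  Theorems~\ref{thm:finite} and~\ref{thm:termination}, apply unchanged
  once we know Theorem~\ref{thm:hashizume} for equivariant programs.

  To see this, let $X_1\rto X_2\rto\cdots$ be an infinite equivariant
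  Minimal Model Program for a klt pair $(X_1,\Delta_1)$ with big boundary.
  For each $i$ there is a birational contraction $X_i\to T_i$ such that
  $K_{X_i}+\Delta_i$ is not nef over $T_i$, and $X_{i+1}$ is the canonical
  model of $(X_i,\Delta_i)$ over $T_i$. Let $Y_1\to X_1$ be a small
  $\Q$-factorialisation. Given a $\Q$-factorial klt pair $Y_i$ crepant over
  $(X_i,\Delta_i)$, run its ordinary Minimal Model Program with scaling
  over $T_i$. This has at least one step, and by \cite{BCHM} it ends with
  a model $Y_{i+1}$ which is crepant over $(X_{i+1},\Delta_{i+1})$. We
  obtain an infinite Minimal Model Program starting from $Y_1$, which
  contradicts Theorem~\ref{thm:hashizume}.
\end{proof}

\end{document}
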